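\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{eg}{Example}[section]
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}

\title{\large\bf Ovals of Hessian curves of real polynomials:\\
asymptotic sharpness of the Harnack bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Hessian curve of a real polynomial of degree $d$ in two variables has at most $(2d-5)(d-3)+1$ ovals by Harnack's theorem. Known constructions reach about half of this number, and the true asymptotics is asked for in Problem 2001-1 of Arnold's collection. In this paper we determine it. Splitting the Hessian into principal parts and remainder parts along a triangulation of the Newton polygon, we reduce the count of ovals to a sign condition on quadratic edge-polynomials. The condition holds on edges that are long enough, and a Diophantine choice of the triangulation makes almost all edges long. We thus obtain Hessian curves with $2d^2-O(d^{5/4})$ ovals. As a consequence, there are smooth surfaces of degree $d$ in $\R P^3$ whose parabolic curves have at least $2d^3-O(d^{9/4})$ components.

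\vskip 0.2cm
{\bf AMS (2020) subject classification:} 14P25; 53A05; 52B20.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $f$ be a real polynomial of degree $d\ge4$ in two variables. A point of the graph $z=f(x,y)$ is {\it elliptic}, {\it parabolic} or {\it hyperbolic} according as
$$
\Hess f:=f_{xx}f_{yy}-f_{xy}^2
$$
is positive, zero or negative there. The set $\Hess f=0$ in $\R^2$ is the {\it Hessian curve} of $f$. We call it {\it nonsingular} if $0$ is a regular value of $\Hess f$. In that case its compact components are simple closed curves, called {\it ovals}. Let $N(d)$ be the largest number of ovals of a nonsingular Hessian curve of a polynomial of degree $d$.

Since $\Hess f$ has degree at most $2d-4$, Harnack's theorem (\cite{Har}) gives
\begin{equation}
N(d)\le(2d-5)(d-3)+1.
\label{harnack}
\end{equation}
General curves of degree $2d-4$ attain this bound. However, they depend on about $2d^2$ coefficients, whereas Hessians depend on only about $d^2/2$, so Hessians might obey a much smaller bound. Similarly, let $P(d)$ be the largest number of components diffeomorphic to a circle in the set of parabolic points of a smooth algebraic surface of degree $d$ in $\R P^3$. The Harnack bound for this number is asymptotic to $10d^3$. Problems 2001-1 and 2001-2 of \cite{Arn} contain the following.
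\begin{description}
\item[Question 1:] {\it What is the true asymptotics of $N(d)$ as $d\to\infty$?}
\item[Question 2:] {\it What is the true asymptotics of $P(d)$ as $d\to\infty$?}
\end{description}

Several constructions have been given for these questions.
\begin{description}
\item[(K1)] Ortiz-Rodr\'iguez (\cite{OR02,OR03}) obtained $N(d)\ge(d-1)(d-2)/2$ from products of affine functions, and $P(d)\ge d(d-1)(d-2)/2$.
\item[(K2)] Ortiz-Rodr\'iguez and Sottile (\cite{ORS}) found Hessian curves with 4, 8 and 11 ovals for $d=4$, $5$ and $6$ respectively.
\item[(K3)] Bertrand and Brugall\'e (\cite{BB}) applied Viro's patchworking (\cite{Viro}) to Hessians and obtained $(d-4)^2$ components for Hessian curves and $d(d-4)^2$ for surfaces.
\end{description}
To our knowledge {\bf(K3)} is the best result for large $d$. It leaves a factor 2 open in {\bf Question 1}.

In this paper we answer {\bf Question 1}, proving that
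$$
N(d)=2d^2-O(d^{5/4}).
$$
We also double the lower bound in {\bf Question 2}, although we do not settle that question.

Our computation resembles that of Zhang, Chen and Zhang (\cite{ZCZ}) for degenerate singular points of planar vector fields. They study a bracket $\mathcal{G}'_\theta\mathcal{H}-\mathcal{G}\mathcal{H}'_\theta$ by following Newton polygons through differentiation, multiplication and addition. This gives the edge-polynomials of the bracket, and their real roots decide its sign. The Hessian is also a difference of two products of derivatives, and we compute its edge-polynomials. While \cite{ZCZ} needs edge-polynomials without nonzero real roots, we need as many real roots as possible. The computation shows that the leading terms of the two products cancel at a vertex, but need not cancel at the midpoint of an edge. On a sufficiently long edge the midpoint therefore dominates, and both roots are real.

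The use of a convex triangulation and a small parameter is due to Viro, and its use for Hessians is due to Bertrand and Brugall\'e. The pattern of signs that our Hessians display is the Harnack distribution familiar from combinatorial patchworking (\cite{IV}). The new ingredients are the criterion for long edges and a triangulation in which almost every edge meets it. We check all signs directly, so no patchworking theorem is invoked.

Section 2 states the main results, Theorems \ref{th:main} and \ref{th:crit}, together with two corollaries. In section 3 we compute the edge-polynomials and the principal parts of the Hessian. In section 4 we construct the triangulation. The main theorems are proved in section 5. Section 6 gives examples, including an explicit bound which exceeds $(d-4)^2$ for every $d\ge500$.

\section{Results on Hessian curves}

\subsection{Concepts on Newton polygon}

Our polynomials have the Newton polygon
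$$
\Pi:=\{(a,b)\in\R^2:a\ge1,\ b\ge1,\ a+b\le d\}.
$$
Let $\Lambda:=\Pi\cap\Z^2$. A function $\nu:\Lambda\to\R$ is called a {\it lifting}. For $\xi\in\R^2$ define
$$
m(\xi):=\min_{v\in\Lambda}\{\nu(v)-\langle\xi,v\rangle\},\qquad
D(\xi):=\{v\in\Lambda:\nu(v)-\langle\xi,v\rangle=m(\xi)\}.
$$
The convex hulls of the sets $D(\xi)$ are the cells of a polygonal subdivision of $\Pi$ (see \cite[Chapter 7]{GKZ}). Suppose that every $D(\xi)$ is affinely independent and that every point of $\Lambda$ is a vertex of the subdivision. Then we call the subdivision a {\it primitive convex triangulation} $\T$. Its vertices, edges and triangles are its {\it simplices}, and we identify each of them with its vertex set when convenient.

By Pick's formula each triangle of $\T$ has area $1/2$, so any two of its edge vectors form a basis of $\Z^2$. Since $\T$ has $(d-2)^2$ triangles and $3(d-2)$ boundary edges, its numbers of interior vertices and interior edges are
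\begin{equation}
\frac{(d-3)(d-4)}{2}\qquad\mbox{and}\qquad\frac{3(d-2)(d-3)}{2}
\label{counts}
\end{equation}
respectively. Their sum is $(2d-5)(d-3)$, one less than the bound \eqref{harnack}.

For distinct points $v=(a,b)$ and $w=(a',b')$ of $\Lambda$, let
\begin{equation}
\begin{aligned}
A(v)&:=ab(a+b-1),\\
B(v,w)&:=(ab'-a'b)^2-ab'(a+b'-1)-a'b(a'+b-1).
\end{aligned}
\label{defAB}
\end{equation}
These are integers, and $A(v)\ge1$. An edge $[v,w]$ is said to be {\it long} if
\begin{description}
\item[(L)] $B(v,w)>A(v)+A(w)$,
\end{description}
and {\it short} otherwise. A triangle is {\it good} if its three edges are long, and {\it bad} otherwise. Let $V(\T)$ and $E(\T)$ be the numbers of interior vertices and interior edges of $\T$, respectively, that lie in no bad triangle.

\subsection{Main theorems}

An oval is called {\it elliptic} (resp.\ {\it hyperbolic}) if $\Hess f$ is positive (resp.\ negative) throughout the open disc that it bounds.

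\begin{thm}
There is an absolute constant $C$ such that, for every $d\ge4$,
$$
(2d-5)(d-3)-Cd^{5/4}\le N(d)\le(2d-5)(d-3)+1.
$$
In particular, $N(d)/d^2\to2$ as $d\to\infty$. Moreover, some polynomial of degree $d$ has a nonsingular Hessian curve with at least $\frac32d^2-Cd^{5/4}$ elliptic ovals and at least $\frac12d^2-Cd^{5/4}$ hyperbolic ovals.
\label{th:main}
\end{thm}

The lower bound comes from the following criterion.

\begin{thm}
Let $\T$ be a primitive convex triangulation of $\Pi$. Then there exist a polynomial $f$ of degree $d$ with nonsingular Hessian curve and $V(\T)+E(\T)$ closed topological discs in $\R^2$, with pairwise disjoint interiors, such that
\begin{description}
\item[(i)] on $V(\T)$ of the discs, $\Hess f$ is positive on the boundary and negative at some interior point;
\item[(ii)] on the other $E(\T)$ discs, $\Hess f$ is negative on the boundary and positive at some interior point.
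\end{description}
Each disc contains an oval in its interior, and hence $N(d)\ge V(\T)+E(\T)$.
\label{th:crit}
\end{thm}

Both theorems are proved in section 5.

\begin{rmk}
{\rm
Theorem \ref{th:main} does not decide whether equality holds in \eqref{harnack} for a given $d$, and we do not claim that the exponent $5/4$ is optimal.
}
\end{rmk}

\subsection{Corollaries}

Problem 2001-1 of \cite{Arn} also concerns the number of all components. Let $N^*(d)$ be the largest number of components, compact or not, of a nonsingular Hessian curve of a polynomial of degree $d$.

\begin{cor}
$N^*(d)=2d^2-O(d^{5/4})$.
\end{cor}

{\bf Proof.}
A noncompact component meets every large circle in at least two points. By B\'ezout's theorem there are at most $2d-4$ such components. Hence $N(d)\le N^*(d)\le N(d)+2d-4$, and Theorem \ref{th:main} applies.
\qquad$\Box$

\medskip
The next result uses the passage from graphs to surfaces that underlies {\bf(K1)} and {\bf(K3)}.

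\begin{cor}
$P(d)\ge d\,N(d)=2d^3-O(d^{9/4})$.
\end{cor}

{\bf Proof.}
Let the Hessian curve of $f$ be nonsingular with $N(d)$ ovals, and let $K$ be a closed disc containing them in its interior. Put $Q(z):=(z-1)\cdots(z-d)$, and let $Z_j$ be the local inverse of $Q$ with $Z_j(0)=j$. For small $\varepsilon>0$ the surface $Q(z)=\varepsilon f(x,y)$, which has degree $d$, contains the $d$ disjoint graphs
$$
z=z_j(x,y):=Z_j(\varepsilon f(x,y)),\qquad (x,y)\in K,\quad j=1,\dots,d.
$$
As $\varepsilon\to0$, the function $Q'(j)(z_j-j)/\varepsilon$ tends to $f$ in $C^3(K)$. Therefore $Q'(j)^2\varepsilon^{-2}\Hess z_j$ tends to $\Hess f$ in $C^1(K)$. Since $0$ is a regular value of $\Hess f$, each graph carries $N(d)$ transversally defined ovals of parabolic points. They persist under a small change of the coefficients of the surface, and such a change can be chosen to make its projective closure smooth.
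\qquad$\Box$

\section{Computation with Newton polygons}

\subsection{Edge-polynomials of the Hessian}

\begin{prop}
Let $f=\sum_{v\in\Lambda}U_v$, where $U_v=c_vx^ay^b$ for $v=(a,b)$. Then
\begin{equation}
x^2y^2\Hess f=-\sum_{v}A(v)U_v^2+\sum_{\{v,w\}}B(v,w)U_vU_w,
\label{hess}
\end{equation}
where the second sum runs over unordered pairs of distinct points of $\Lambda$.
\label{pr:hess}
\end{prop}

{\bf Proof.}
Differentiation gives
$$
x^2f_{xx}=\sum a(a-1)U_v,\quad y^2f_{yy}=\sum b(b-1)U_v,\quad xyf_{xy}=\sum ab\,U_v.
$$
After multiplication and subtraction, the coefficient of $U_v^2$ is
$$
a(a-1)b(b-1)-a^2b^2=-A(v).
$$
For $w=(a',b')\ne v$, the coefficient of $U_vU_w$ is
$$
a(a-1)b'(b'-1)+a'(a'-1)b(b-1)-2aba'b'=B(v,w).
$$
This proves \eqref{hess}.
\qquad$\Box$

\medskip
Thus an edge $[v,w]$ contributes to the Hessian the {\it edge-polynomial}
\begin{equation}
-A(v)+B(v,w)\,\theta-A(w)\,\theta^2,\qquad\theta=U_w/U_v.
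\label{edgepoly}
\end{equation}
Condition {\bf(L)} says that it is positive at $\theta=1$. In that case its coefficients have the signs $(-,+,-)$ and it has two positive roots.

\subsection{A criterion for long edges}

\begin{prop}
Let $v,w\in\Lambda$, and write $v+w=(X,Y)$ and $w-v=(p,j-p)$. If
$$
|p|-|j|\ge2\sqrt{\frac{XY}{X+Y}},
$$
then $[v,w]$ is long. In particular, $[v,w]$ is long if $|p|-|j|\ge2\sqrt{\min\{X,Y\}}$ or if $|p|-|j|\ge\sqrt{2d}$.
\label{pr:long}
\end{prop}

{\bf Proof.}
Let $v=(a,b)$, $w=(a',b')$ and $\Delta:=ab'-a'b$. By \eqref{defAB},
\begin{align*}
B(v,w)-A(v)-A(w)&=\Delta^2-(a^2+a'^2)Y-(b^2+b'^2)X+XY\\
&>\Delta^2-XY(X+Y).
\end{align*}
On the other hand,
$$
2\Delta=\det(v+w,w-v)=Xj-(X+Y)p,
$$
so that $2|\Delta|\ge(X+Y)(|p|-|j|)$. The hypothesis then gives $\Delta^2\ge XY(X+Y)$, and {\bf(L)} follows. The last sentence holds because $XY/(X+Y)\le\min\{X,Y\}$ and $4XY/(X+Y)\le X+Y\le2d$.
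\qquad$\Box$

\subsection{Principal parts and remainder parts}

Let $\T$ be a primitive convex triangulation with lifting $\nu$. For each simplex $\sigma$ of $\T$, let $\beta_\sigma$ be its barycenter and fix a point $\xi_\sigma\in\R^2$ with $D(\xi_\sigma)=\sigma$. Every $q\in\Pi$ can be written uniquely as
\begin{equation}
q=\sum_{i=0}^r\lambda_i\beta_{\sigma_i},\qquad
\sigma_0\subsetneq\cdots\subsetneq\sigma_r,\quad\lambda_i>0,\quad\sum_{i=0}^r\lambda_i=1.
\label{bary}
\end{equation}
Define $\iota(q):=\sum_i\lambda_i\xi_{\sigma_i}$. The map $\iota:\Pi\to\R^2$ is continuous, being affine on each simplex of the barycentric subdivision.

\begin{lm}
For $q$ as in \eqref{bary} we have $D(\iota(q))=\sigma_0$. In particular, $D(\iota(q))\subset\sigma$ whenever $q$ lies in the simplex $\sigma$. Moreover, $\iota$ is injective.
\label{lm:iota}
\end{lm}

{\bf Proof.}
The function $v\mapsto\nu(v)-\langle\iota(q),v\rangle$ is a combination, with positive weights, of the functions $v\mapsto\nu(v)-\langle\xi_{\sigma_i},v\rangle$. Their sets of minimum points are the $\sigma_i$, whose intersection is $\sigma_0\ne\emptyset$. Hence the combination has $\sigma_0$ as its set of minimum points. If $q\in\sigma$, then all the $\sigma_i$ are faces of $\sigma$.

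For injectivity we show, by induction on $r$, that $\xi:=\iota(q)$ determines $q$. It determines $\sigma_0=D(\xi)$. If $r=0$, then $\xi=\xi_{\sigma_0}$. If $r\ge1$, then
$$
\xi=\lambda_0\xi_{\sigma_0}+(1-\lambda_0)\iota(q'),
$$
where $q'$ has the shorter chain $\sigma_1\subsetneq\cdots\subsetneq\sigma_r$. By the first part, $D=\sigma_1$ at $\iota(q')$, while $D=\sigma_0$ at every other point of the segment from $\xi_{\sigma_0}$ to $\iota(q')$. Thus $\xi\ne\xi_{\sigma_0}$, and $\iota(q')$ is the first point with $D\ne\sigma_0$ on the ray from $\xi_{\sigma_0}$ through $\xi$. So $\xi$ determines whether $r=0$, and otherwise it determines $\iota(q')$ and $\lambda_0$. The induction hypothesis then determines $q'$.
\qquad$\Box$

\medskip
For $0<t<1$ consider the polynomial of degree $d$
\begin{equation}
f_t(x,y):=\sum_{v=(a,b)\in\Lambda}t^{\nu(v)}x^ay^b.
\label{ft}
\end{equation}
For $s=(s_1,s_2)\in\{\pm1\}^2$ and $v=(a,b)\in\Z^2$, write $s^v:=s_1^as_2^b$. For $q\in\Pi$ and $\xi=(\xi_1,\xi_2):=\iota(q)$, let
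$$
\Phi_s(q):=(s_1t^{-\xi_1},s_2t^{-\xi_2}),\qquad
u_v(q):=t^{\nu(v)-\langle\xi,v\rangle-m(\xi)}.
$$
By Lemma \ref{lm:iota}, $\Phi_s$ embeds $\Pi$ in the open quadrant with signs $s$. Moreover, $0<u_v(q)\le1$, and $u_v(q)=1$ exactly when $v\in D(\iota(q))$. For a simplex $\sigma$ we call
$$
\mathcal{P}_{\sigma,s}(q):=-\sum_{v\in\sigma}A(v)u_v^2+\sum_{\{v,w\}\subset\sigma}s^{w-v}B(v,w)u_vu_w
$$
the {\it principal part} of the Hessian on $\sigma$, where the sums run over vertices of $\sigma$.

\begin{prop}
For all sufficiently small $t$ the following holds. If $q$ lies in a simplex $\sigma$ and $|\mathcal{P}_{\sigma,s}(q)|\ge1$, then $\Hess f_t$ is nonzero at $\Phi_s(q)$ and has the sign of $\mathcal{P}_{\sigma,s}(q)$.
\label{pr:sign}
\end{prop}

{\bf Proof.}
At $\Phi_s(q)$ the monomial of $f_t$ with exponent $v$ equals $t^{m(\xi)}s^vu_v$. By Proposition \ref{pr:hess},
$$
t^{-2m(\xi)}x^2y^2\Hess f_t=\mathcal{P}_{\sigma,s}(q)+\mathcal{R}_{\sigma,s}(q),
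$$
where each term of the {\it remainder part} $\mathcal{R}_{\sigma,s}$ contains a factor $u_v$ with $v$ not a vertex of $\sigma$. By Lemma \ref{lm:iota}, the exponent of $t$ in such a factor is positive for every $q\in\sigma$. It is continuous in $q$ and independent of $t$, so it has a positive lower bound on the compact set $\sigma$. Hence $\mathcal{R}_{\sigma,s}\to0$ uniformly on $\sigma$ as $t\to0$. There are finitely many pairs $(\sigma,s)$, and it suffices to take $t$ so small that all $|\mathcal{R}_{\sigma,s}|<1/2$.
\qquad$\Box$

\section{Triangulations with few short edges}

By Proposition \ref{pr:long}, we want edges that are roughly parallel to $(1,-1)$ and not too small. We obtain them from a lifting that is almost flat in one irrational direction.

\subsection{Perturbation of a lifting}

\begin{lm}
Let $\nu_0$ be a lifting for which every singleton $\{v\}\subset\Lambda$ is one of the sets $D(\xi)$. Then there are liftings $\nu$ arbitrarily close to $\nu_0$ that define primitive convex triangulations. If $\nu$ is close enough, its triangulation contains every triangle whose vertex set is one of the sets $D(\xi)$ of $\nu_0$.
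\label{lm:pert}
\end{lm}

{\bf Proof.}
For an affinely dependent set $S\subset\Lambda$, the liftings that agree on $S$ with an affine function form a proper linear subspace. Choose $\nu$ outside these finitely many subspaces. Since $\nu$ agrees with an affine function on each $D(\xi)$, every $D(\xi)$ is affinely independent.

Suppose that $\sigma=D(\xi)$ for $\nu_0$, where $\sigma$ is a point or a triangle. For $\nu$ near $\nu_0$ there is $\xi'$ near $\xi$ such that $\nu(v)-\langle\xi',v\rangle$ is constant on the vertices of $\sigma$. The values at the other points of $\Lambda$ remain strictly larger, so $\sigma=D(\xi')$ for $\nu$.
\qquad$\Box$

\subsection{A thin triangulation}

Let $L:=\lceil d^{1/4}\rceil\ge2$ and $\varphi:=(1+\sqrt5)/2$, and let $F_0=0$, $F_1=1$, $F_2=1,\dots$ be the Fibonacci numbers. Define
$$
g_0:=(1,-1),\qquad g_1:=(L,1-L),\qquad g_{r+1}:=g_r+g_{r-1}\quad(r\ge1).
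$$
Any two consecutive vectors form a basis of $\Z^2$, and for $r\ge1$,
\begin{equation}
g_r=(p_r,F_r-p_r),\qquad
p_r=F_{r-1}+LF_r\le\tfrac32LF_r,\qquad F_r\le\varphi^{r-1}.
\label{gr}
\end{equation}
Let $\ell$ be the linear form on $\R^2$ with $\ell(g_0)=1$ and $\ell(g_1)=-1/\varphi$. It is injective on $\Z^2$, and the recurrence gives $\ell(g_r)=(-1/\varphi)^r$. The next lemma rests on the classical fact that $\varphi$ is badly approximable.

\begin{lm}
Let $e=(p,j-p)\in\Z^2\setminus\{0\}$ and let $J\ge1$ be an integer. If $|\ell(e)|\le\varphi^{-J}$, then $|p|-|j|\ge L\varphi^J/8$.
\label{lm:dio}
\end{lm}

{\bf Proof.}
We have $e=ig_0+jg_1$ with $i:=p-jL$, so $\ell(e)=i-j/\varphi$. The product
$$
(i-j/\varphi)(i+j\varphi)=i^2+ij-j^2
$$
is a nonzero integer, whence $|i+j\varphi|\ge\varphi^J$. The two factors differ by $\sqrt5\,j$, so
$$
\sqrt5\,|j|\ge\varphi^J-\varphi^{-J}\ge\varphi^{J}(1-\varphi^{-2})=\varphi^{J-1}.
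$$
Since $\sqrt5\,\varphi<4$, we get $|j|>\varphi^J/4$, and in particular $|j|\ge1$. Next, $p=\ell(e)+j(L+1/\varphi)$ and $|\ell(e)|\le1/\varphi\le|j|/\varphi$, which give $|p|\ge L|j|$. Therefore $|p|-|j|\ge(L-1)|j|\ge L\varphi^J/8$.
\qquad$\Box$

\begin{lm}
There is a primitive convex triangulation $\T_*$ of $\Pi$ in which every edge $[v,w]$ satisfies
\begin{equation}
|\ell(w-v)|\le|\ell(w'-v')|\quad\mbox{for all }v',w'\in\Lambda\mbox{ with }v'+w'=v+w.
\label{thin}
\end{equation}
\label{lm:thin}
\end{lm}

{\bf Proof.}
Let $\nu_0:=\ell^2$. Given $v\in\Lambda$, choose $\xi$ with $\langle\xi,\cdot\rangle=2\ell(v)\ell(\cdot)$. Then
$$
\nu_0(w)-\langle\xi,w\rangle=\ell(w-v)^2-\ell(v)^2,
$$
which attains its minimum on $\Lambda$ only at $w=v$. By Lemma \ref{lm:pert}, some $\nu$ near $\nu_0$ defines a primitive convex triangulation $\T_*$. We take $\nu$ so close that each of the finitely many valid inequalities of the form $\nu_0(v')+\nu_0(w')<\nu_0(v)+\nu_0(w)$ also holds for $\nu$.

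Suppose that an edge $[v,w]$ of $\T_*$ violates \eqref{thin} for some $v',w'$. From the identity
$$
2\nu_0(v)+2\nu_0(w)=\ell(v+w)^2+\ell(w-v)^2
$$
and the choice of $\nu$, we get $\nu(v')+\nu(w')<\nu(v)+\nu(w)$. Take $\xi$ with $D(\xi)=\{v,w\}$, and subtract $\langle\xi,v'+w'\rangle=\langle\xi,v+w\rangle$ from both sides. The right side becomes $2m(\xi)$ and the left side is at least $2m(\xi)$, a contradiction.
\qquad$\Box$

\subsection{Estimate of the number of bad triangles}

\begin{prop}
The triangulation $\T_*$ has at most $4\cdot10^4d^{5/4}$ bad triangles.
\label{pr:bad}
\end{prop}

{\bf Proof.}
Let $[v,w]$ be an edge of $\T_*$, and put $(X,Y):=v+w$ and $\mu:=\min\{X,Y\}$. We claim that the edge is long if
\begin{equation}
\mu\ge2048L\qquad\mbox{and}\qquad2d-X-Y\ge42L.
\label{far}
\end{equation}

Let $J\ge1$ be the least integer with $\varphi^J\ge16\sqrt\mu/L$. Then $\varphi^{J-1}\le\max\{1,16\sqrt\mu/L\}$. The vectors $g_J$, $g_{J+1}$ and $g_{J+2}$ represent the three nonzero classes of $\Z^2$ modulo 2. The vector $w-v$ belongs to a basis of $\Z^2$, so $v+w$ is nonzero modulo 2. Hence there is $r\in\{J,J+1,J+2\}$ such that
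$$
v':=\tfrac12(v+w-g_r)\qquad\mbox{and}\qquad w':=\tfrac12(v+w+g_r)
$$
are lattice points. By \eqref{gr},
$$
F_r\le\varphi^{J+1}\le\max\{3,\,42\sqrt\mu/L\},\qquad
p_r\le\max\{5L,\,63\sqrt\mu\}.
$$
Since $\mu\le d\le L^4$, we have $F_r\le42L\le2d-X-Y$. Since $\mu\ge2048L\ge4096$, we have $p_r\le\mu-2$. Both coordinates of $g_r$ have absolute value at most $p_r$, and their sum is $F_r$. Thus $v'$ and $w'$ have coordinates at least 1 and coordinate sums at most $d$, that is, $v',w'\in\Lambda$.

Now \eqref{thin} gives $|\ell(w-v)|\le|\ell(g_r)|\le\varphi^{-J}$. Writing $w-v=(p,j-p)$, we obtain from Lemma \ref{lm:dio} that
$$
|p|-|j|\ge L\varphi^J/8\ge2\sqrt\mu.
$$
The edge is long by Proposition \ref{pr:long}, which proves the claim.

Distinct edges have distinct midpoints, and hence distinct pairs $(X,Y)$. Among the pairs of positive integers with $X+Y\le2d$, at most $2d\,(2\cdot2048+42)L=8276\,dL$ violate \eqref{far}. This bounds the number of short edges. Each edge lies in at most two triangles and $L\le2d^{1/4}$, so there are at most $33104\,d^{5/4}$ bad triangles.
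\qquad$\Box$

\section{Proofs for main theorems}

{\bf Proof of Theorem \ref{th:crit}.}
Let $\nu$ be a lifting of $\T$, and fix $t$ as in Proposition \ref{pr:sign}. Note that a long edge satisfies $B(v,w)-A(v)-A(w)\ge1$, because these numbers are integers.

\medskip
{\bf Step 1:} {\it Construct a disc for each interior vertex that lies in no bad triangle.}

Let $v$ be such a vertex, and take $s=(1,1)$. Let $S_v$ be the star of $v$ in the barycentric subdivision of $\T$. It is a closed disc with $v$ in its interior. At $q=v$ we have $u_v=1$, so
$$
\mathcal{P}_{\{v\},s}(v)=-A(v)\le-1.
$$
The boundary of $S_v$ consists of the segments $[\beta_e,\beta_\tau]$, where $e=\{v,w\}$ is an edge of a triangle $\tau=\{v,w,z\}$. On such a segment $u_v=u_w=1$ by Lemma \ref{lm:iota}. Since $\tau$ is good and $0<u_z\le1$,
$$
\mathcal{P}_{\tau,s}=\{B(v,w)-A(v)-A(w)\}+u_z\{B(v,z)+B(w,z)-A(z)u_z\}\ge1.
$$
By Proposition \ref{pr:sign}, $\Hess f_t$ is positive on the boundary of the disc $\Phi_s(S_v)$ and negative at the interior point $\Phi_s(v)$. Stars of different vertices have disjoint interiors. This gives $V(\T)$ discs as in {\bf(i)}, all in the positive quadrant.

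\medskip
{\bf Step 2:} {\it Construct a disc for each interior edge that lies in no bad triangle.}

Let $e=\{v,w\}$ be such an edge, lying in the triangles $\tau=\{v,w,z\}$ and $\tau'=\{v,w,z'\}$. The union $S_e:=\tau\cup\tau'$ is a closed disc with $\beta_e$ in its interior.

Since $w-v$ is nonzero modulo 2, there is exactly one $s=s(e)\ne(1,1)$ with $s^{w-v}=1$. The pairs $(w-v,z-v)$ and $(w-v,z'-v)$ are bases of $\Z^2$, and $s\ne(1,1)$. Hence
\begin{equation}
s^{z-v}=s^{z-w}=s^{z'-v}=s^{z'-w}=-1.
\label{parity}
\end{equation}
At $q=\beta_e$ we have $u_v=u_w=1$, so
$$
\mathcal{P}_{e,s}(\beta_e)=B(v,w)-A(v)-A(w)\ge1.
$$
On the side $\{v,z\}$ of $S_e$, Lemma \ref{lm:iota} gives $\max\{u_v,u_z\}=1$. This side is long, so $B(v,z)>0$, and \eqref{parity} yields
$$
\mathcal{P}_{\{v,z\},s}=-A(v)u_v^2-A(z)u_z^2-B(v,z)u_vu_z\le-1.
$$
The same holds on the other three sides. By Proposition \ref{pr:sign}, $\Hess f_t$ is negative on the boundary of the disc $\Phi_s(S_e)$ and positive at the interior point $\Phi_s(\beta_e)$.

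By \eqref{parity}, two distinct edges with the same $s$ never lie in a common triangle, so their discs have disjoint interiors. Discs with different $s$ lie in different open quadrants, none of which is the positive one. This gives $E(\T)$ discs as in {\bf(ii)}.

\medskip
{\bf Step 3:} {\it Make the Hessian curve nonsingular.}

Let $M(x,y)$ be the matrix of second derivatives of $f_t$, regarded as a point of the space $\R^3$ of symmetric $2\times2$ matrices. The set $\{\det=0\}$ is the union of the point $0$ and a smooth surface $\Sigma$, on which the differential of $\det$ does not vanish. The map
$$
(x,y,G)\mapsto M(x,y)+G,\qquad G\in\R^3,
$$
is a submersion. By Theorem A2, for almost every $G$ the map $M+G:\R^2\to\R^3$ is transverse to both $\Sigma$ and $\{0\}$. For dimensional reasons it then avoids $0$, and therefore $0$ is a regular value of $\det(M+G)$.

Let $f$ be the sum of $f_t$ and the quadratic form whose matrix of second derivatives is such a $G$. Then $f$ has degree $d$ and a nonsingular Hessian curve. If $G$ is small, the strict inequalities of {\bf Steps 1} and {\bf 2} persist, since they concern compact sets.

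In each disc $\Hess f$ changes sign, but it does not vanish on the boundary. Hence some component of the Hessian curve lies in the interior of the disc, and this component is an oval. The proof is completed.
\qquad$\Box$

\bigskip
{\bf Proof of Theorem \ref{th:main}.}
We first recall why \eqref{harnack} holds. The ovals of a nonsingular Hessian curve persist under a small change of the coefficients of the polynomial $\Hess f$. Such a change can be chosen to give a nonsingular projective curve of degree $2d-4$, to which Theorem A1 applies.

For the lower bound, take the triangulation $\T_*$ and let $n$ be its number of bad triangles. Each of them has three vertices and three edges, so \eqref{counts} gives
\begin{equation}
V(\T_*)\ge\frac{(d-3)(d-4)}{2}-3n,\qquad
E(\T_*)\ge\frac{3(d-2)(d-3)}{2}-3n.
\label{VE}
\end{equation}
By Theorem \ref{th:crit},
$$
N(d)\ge V(\T_*)+E(\T_*)\ge(2d-5)(d-3)-6n,
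$$
and $n\le4\cdot10^4d^{5/4}$ by Proposition \ref{pr:bad}. This proves the lower bound.

Finally, consider the polynomial and the discs given by Theorem \ref{th:crit} for $\T_*$. By \eqref{harnack}, the number of ovals exceeds the number of discs by at most $6n+1$. So all but at most $6n+1$ discs contain exactly one oval. In such a disc, $\Hess f$ has the sign of the boundary outside the oval and the opposite sign inside it. The oval is therefore hyperbolic in case {\bf(i)} and elliptic in case {\bf(ii)}. The last assertion of the theorem now follows from \eqref{VE}, after enlarging $C$.
\qquad$\Box$

\section{Applications}

The first example shows the difference between short and long edges.

\begin{eg}
{\rm
For the edge joining $(1,2)$ with $(2,1)$ we have
$$
\Hess(xy^2+x^2y)=-4y^2-4xy-4x^2.
$$
The edge-polynomial $-4-4\theta-4\theta^2$ has no real roots, and the graph has no elliptic points. For the edge joining $(1,4)$ with $(4,2)$ we have
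$$
\Hess(xy^4+x^4y^2)=-16y^6+80x^3y^4-40x^6y^2.
$$
This edge is long because $80>16+40$. The two positive roots of $-16+80\theta-40\theta^2$ bound a band of elliptic points around the curve $x^3=y^2$. In {\bf Step 1} of section 5, bands of this kind join up to surround a hyperbolic region. In {\bf Step 2}, a single band is closed off at both ends.
}
\end{eg}

The constant in Proposition \ref{pr:bad} is large. A periodic triangulation gives a weaker error term, of order $d^{3/2}$, but with small constants.

\begin{eg}
{\rm
Let $k:=\lceil\sqrt{2d}\,\rceil$ and assume that $d\ge4k+7$. We show that
\begin{equation}
N(d)\ge2(d-4k-6)(d-4k-7).
\label{explicit}
\end{equation}
The vectors $e_1:=(k+1,-k)$ and $e_2:=(k+2,-k-1)$ form a basis of $\Z^2$. Put $e_3:=e_1+e_2$ and define
$$
\nu_0(ie_1+je_2):=i^2-ij+j^2.
$$
For the Euclidean structure given by $\nu_0$, the edges with vectors $\pm e_1,\pm e_2,\pm e_3$ divide the plane into equilateral triangles. Completing the square shows that the sets $D(\xi)$ are exactly the sets of points of $\Lambda$ nearest to some point of the plane. Hence they include every point of $\Lambda$ and every equilateral triangle of this tiling with vertices in $\Lambda$. By Lemma \ref{lm:pert}, some primitive convex triangulation $\T$ contains all those triangles.

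In the notation of Proposition \ref{pr:long}, the vectors $e_1$, $e_2$ and $e_3$ have $|p|-|j|=k$, $k+1$ and $2k+1$ respectively. All those triangles are therefore good.

Let $v=(a,b)$ be a lattice point with
$$
a\ge2k+4,\qquad b\ge2k+2,\qquad a+b\le d-2.
$$
Its six neighbors $v\pm e_i$ lie in $\Lambda$. So $v$ is counted in $V(\T)$, and the three edges $[v,v+e_i]$ are counted in $E(\T)$. There are $(d-4k-6)(d-4k-7)/2$ such points, and \eqref{explicit} follows from Theorem \ref{th:crit}.

Since $4k+7<4\sqrt{2d}+11$, the bound \eqref{explicit} exceeds $(d-4)^2$ whenever $(\sqrt2-1)d\ge8\sqrt d+12$. This holds for all $d\ge500$. For $d=1000$ we obtain $1{,}323{,}564$ ovals, compared with $992{,}016$ in {\bf(K3)} and the upper bound $1{,}989{,}016$ in \eqref{harnack}.
}
\end{eg}

\appendix
\section{Appendix: useful theorems}

{\bf Theorem A1} ({\bf Harnack}, \cite{Har}).
{\it A nonsingular real algebraic curve of degree $m$ in $\R P^2$ has at most $(m-1)(m-2)/2+1$ connected components.}

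\medskip
\noindent
{\bf Theorem A2} ({\bf Transversality Theorem}, \cite[Chapter 2, \S3]{GP}).
{\it Let $\mathcal{X}$, $\mathcal{S}$ and $\mathcal{Y}$ be smooth manifolds without boundary, and let $\mathcal{Z}$ be a submanifold of $\mathcal{Y}$. If a smooth map $\Psi:\mathcal{X}\times\mathcal{S}\to\mathcal{Y}$ is transverse to $\mathcal{Z}$, then $\Psi(\cdot,G)$ is transverse to $\mathcal{Z}$ for almost every $G\in\mathcal{S}$.}

\end{document}
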